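\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{lem}[thm]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\db}{\bar\partial_b}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title[Embeddability and the CR Paneitz operator]{An Elementary Proof of Embeddability for CR 3-Manifolds with Nonnegative Paneitz Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^3$ be a closed strictly pseudoconvex CR manifold whose CR Paneitz operator is nonnegative. Chanillo, Chiu and Yang proved that the minimum of the Webster curvature, if positive, bounds the nonzero eigenvalues of the Kohn Laplacian from below, and that $M$ is embeddable if its CR Yamabe constant is positive. We give a short proof of this theorem which needs neither the Heisenberg calculus nor a change of contact form. It shows that the hypothesis on the Yamabe constant is unnecessary. The same estimate also lets us construct the embedding without Kohn's microlocal regularity theorem.
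\end{abstract}

\maketitle

\section{Introduction, Statements and Notation}

A closed strictly pseudoconvex CR manifold of dimension at least five embeds in some $\C^n$ \cite{BD}, while one of dimension three may fail to do so \cite{R,BE}. In \cite{CCY}, Chanillo, Chiu and Yang found a CR invariant condition which guarantees an embedding in dimension three. The purpose of this paper is to prove their theorem by elementary means.

Our conventions are those of \cite{L} and \cite{CCY}. Let $(M,J,\theta)$ be a closed pseudohermitian 3-manifold, with contact bundle $\xi=\ker\theta$, Reeb field $T$, Webster curvature $R$ and torsion $A_{11}$. Let $Z_1$ be a local frame of $T_{1,0}$ with $h_{1\bar1}=1$. The subscripts $0,1,\bar1$ denote covariant derivatives along $T,Z_1,Z_{\bar1}$. We shall use integration by parts with respect to $\theta\wedge d\theta$, and the commutation relations \cite[(2.14) and Lemma 2.3]{L}
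\begin{equation}\label{comm}
\begin{gathered}
\psi_{1\bar1}-\psi_{\bar11}=i\psi_0,\qquad \psi_{01}-\psi_{10}=A_{11}\psi_{\bar1},\\
\psi_{11\bar1}-\psi_{1\bar11}=i\psi_{10}+R\psi_1 .
\end{gathered}
\end{equation}
We write $\langle\ ,\ \rangle$ and $\|\cdot\|$ for the $L^2$ inner product and norm, and $\|\cdot\|_s$ for the norm of the ordinary Sobolev space $H^s$. The letters $C$ and $c$ denote positive constants which may change from line to line.

The Kohn Laplacian and the CR Paneitz operator are
\[
\Box_b\varphi=2\db^*\db\varphi=-2\varphi_{\bar11},\qquad
P_0\varphi=(\varphi_{\bar111}+iA_{11}\varphi_{\bar1})_{\bar1}.
\]
As usual, $\db$ is given its maximal domain in $L^2$ and $\db^*$ is its Hilbert space adjoint. Then $\Box_b$ is nonnegative and self-adjoint, and its kernel is the space $\cH$ of $L^2$ CR functions.

\begin{de}
We write $P_0\ge0$ if $\langle P_0\varphi,\varphi\rangle\ge0$ for every $\varphi\in C^\infty(M)$. We call $M$ embeddable if there is a smooth embedding $M\to\C^n$, for some $n$, whose components are CR functions.
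\end{de}

\begin{thm}\label{main}
Let $M^3$ be a closed pseudohermitian manifold with $P_0\ge0$.
\begin{enumerate}
\item[(a)] If $R>0$, then $\spec(\Box_b)\subset\{0\}\cup[\min R,\infty)$. In particular, every nonzero eigenvalue is at least $\min R$.
\item[(b)] Whatever the sign of $R$, the range of $\Box_b$ is closed and $M$ is embeddable.
\end{enumerate}
\end{thm}

\begin{rem}
The main theorem of \cite{CCY} consists of (a), closed range when $R>0$, and embeddability when the CR Yamabe constant is positive. It is therefore contained in Theorem \ref{main}. Whether the positivity assumption can be dropped is asked at the end of \cite[Section 4]{T2}, and the criterion is still quoted with that assumption in \cite{HT}. Part (b) answers this question. Since Takeuchi \cite{T1} has shown that $P_0\geq0$ on every embeddable $M^3$, the two conditions are equivalent.
\end{rem}

The proof in \cite{CCY} is also the one presented in the survey \cite{T2}, and we know of no other. It integrates a Bochner formula for a smooth eigenfunction. To pass from eigenfunctions to closed range, it uses the theorem of Burns and Epstein \cite[Theorem 1.3]{BE} that the positive spectrum of $\Box_b$ consists of eigenvalues with smooth eigenfunctions. That theorem rests on the Heisenberg calculus of \cite{BG}. The Yamabe hypothesis is then used to find a contact form with $R>0$. The last step is the following result.

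\medskip
\noindent{\bf Theorem} [{\bf Boutet de Monvel--Kohn} \cite{BD,K1,K}]. {\it A closed pseudohermitian 3-manifold on which $\Box_b$ has closed range in $L^2$ is embeddable.}
\medskip

We now describe our argument. In Section 2 we do not look at eigenfunctions at all. The Bochner identity gives an inequality for every smooth function, a short regularization extends it to the domain of $\Box_b$, and (a) follows from the spectral theorem. For (b) we keep the term $\|\varphi_{\bar1\bar1}\|^2$, which is discarded in \cite{CCY}. It shows that $\Box_b\varphi$ controls \emph{both} horizontal derivatives of $\db\varphi$. The curvature term is then of lower order, and closed range follows by compactness.

If the theorem of Boutet de Monvel and Kohn is quoted, as it is in \cite{CCY}, the proof ends with Section 2. In Section 3 we show that it need not be quoted. Our estimate makes the Szeg\H{o} projector vary smoothly under the Reeb flow, and this replaces Kohn's microlocal analysis. The complete proof thus uses only \eqref{comm}, basic Hilbert space and elliptic theory, and the textbook estimate \eqref{sub} below.

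Several ingredients are borrowed. Proposition \ref{boch} is the integrated form of the Bochner formula of \cite{CCY}. Lemma \ref{core} is known, for instance from Chernoff's theorem \cite{Ch}, and we prove it by a regularization in the manner of Kato and Okazawa \cite{O}. Li, Son and Wang \cite[Section 3]{LSW} combine a Bochner formula with \eqref{sub} in dimensions five and higher, where Hodge theory is available. Contour integrals for the Szeg\H{o} projector appear in the stability arguments of \cite{BE,CCY}, and testing the regularity of an operator by conjugating it with flows goes back to Cordes \cite{Co}. Lemma \ref{peak} and the way it is used are due to Boutet de Monvel \cite{BD}.

\section{The Closed Range Criterion}

\begin{prop}\label{boch}
For every $\varphi\in C^\infty(M)$,
\begin{equation}\label{id}
\tfrac12\|\Box_b\varphi\|^2=\|\varphi_{\bar1\bar1}\|^2+\int_M R|\varphi_{\bar1}|^2+\langle P_0\bar\varphi,\bar\varphi\rangle .
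\end{equation}
\end{prop}

\begin{proof}
Put $\psi=\bar\varphi$. The relations \eqref{comm} give
\[
\psi_{\bar111}+iA_{11}\psi_{\bar1}=\psi_{1\bar11}-i\psi_{10}=2\psi_{1\bar11}-\psi_{11\bar1}+R\psi_1 .
\]
Multiplying by $-\overline{\psi_1}$ and integrating by parts, we get
\[
\langle P_0\psi,\psi\rangle=2\|\psi_{1\bar1}\|^2-\|\psi_{11}\|^2-\int_M R|\psi_1|^2 ,
\]
which is \eqref{id}.
\end{proof}

Choose smooth real functions $\chi_1,\dots,\chi_m$ with $\sum\chi_j^2=1$, each supported in the domain of a frame $Z_1$, and put $L_j=\chi_jZ_{\bar1}$. These are global vector fields with $\sum|L_j\varphi|^2=|\varphi_{\bar1}|^2$. Hence $\Box_b=2\sum L_j^*L_j$, where $L_j^*$ is the formal adjoint.

\begin{lem}\label{core}
$C^\infty(M)$ is dense in $\Dom\Box_b$ for the graph norm.
\end{lem}

\begin{proof}
Let $N=1+d^*d$, formed with any Riemannian metric and the measure $\theta\wedge d\theta$, so that we may take $\|u\|_1^2=\langle Nu,u\rangle$. For $L=L_j$, the commutator $[L,N]$ has order two and so maps $H^1$ to $H^{-1}$. Thus, for smooth $u$,
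\begin{align*}
\re\langle L^*Lu,Nu\rangle&=\|Lu\|_1^2+\re\langle Lu,[L,N]u\rangle\\
&\ge\|Lu\|_1^2-C\|Lu\|_1\|u\|_1\ge-C^2\|u\|_1^2 .
\end{align*}
Summing over $j$ gives $\re\langle\Box_bu,Nu\rangle\ge-C\langle Nu,u\rangle$, and by continuity this holds for all $u\in H^2$.

Let $h\in L^2$ be orthogonal to $(\Box_b+1)C^\infty(M)$, and hence to $(\Box_b+1)H^2$. Put $u=(1+\varepsilon N)^{-1}h\in H^2$. Since $\varepsilon Nu=h-u$,
\[
0=\re\langle(\Box_b+1)u,\,u+\varepsilon Nu\rangle\ge\|u\|^2-C\langle h-u,u\rangle .
\]
As $\varepsilon\downarrow0$ we have $u\to h$ in $L^2$, so $h=0$. Therefore $(\Box_b+1)C^\infty(M)$ is dense in $L^2$. The lemma follows, because $\Box_b+1$ is an isomorphism from $\Dom\Box_b$ onto $L^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}(a)]
Since $P_0\ge0$ and $2\|\varphi_{\bar1}\|^2=\langle\Box_b\varphi,\varphi\rangle$, the identity \eqref{id} gives
\[
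\|\Box_b\varphi\|^2\ge(\min R)\,\langle\Box_b\varphi,\varphi\rangle
\]
for smooth $\varphi$. By Lemma \ref{core} the same holds on $\Dom\Box_b$. The spectral theorem now gives $\lambda^2\ge\lambda\min R$ for every $\lambda\in\spec(\Box_b)$.
\end{proof}

Let $V\subset L^2$ be the completion of $C^\infty(M)$ in the norm
\[
\|u\|_V^2=\|u\|^2+\|u_1\|^2+\|u_{\bar1}\|^2 .
\]
The sections of $\xi$ and their brackets span $TM$. So H\"ormander's estimate \cite[Theorem 8.2.5]{CS} provides $\delta>0$ such that
\begin{equation}\label{sub}
\|u\|_{\delta}\le C\|u\|_V,\qquad u\in C^\infty(M).
\end{equation}
By Rellich's lemma, the inclusion $V\subset L^2$ is compact.

\begin{proof}[\bf Proof of Theorem \ref{main}(b): closed range]
The derivatives of $L_j\varphi=\chi_j\varphi_{\bar1}$ along $Z_1$ and $Z_{\bar1}$ are $\chi_j\varphi_{\bar11}$ and $\chi_j\varphi_{\bar1\bar1}$, up to bounded multiples of $\varphi_{\bar1}$. Now $\varphi_{\bar11}=-\frac12\Box_b\varphi$, while \eqref{id} and $P_0\ge0$ give
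\[
\|\varphi_{\bar1\bar1}\|^2\le\tfrac12\|\Box_b\varphi\|^2+\max|R|\,\|\varphi_{\bar1}\|^2 .
\]
Hence, for smooth $\varphi$,
\begin{equation}\label{key}
\sum_j\|L_j\varphi\|_V^2\le C\big(\|\Box_b\varphi\|^2+\langle\Box_b\varphi,\varphi\rangle\big).
\end{equation}
By Lemma \ref{core}, every $\varphi\in\Dom\Box_b$ has $L_j\varphi\in V$ and satisfies \eqref{key}.

Let $E$ be the spectral subspace of $\Box_b$ for the interval $(0,1]$. For $\varphi\in E$ we have $\|\Box_b\varphi\|^2\le\langle\Box_b\varphi,\varphi\rangle=2\sum\|L_j\varphi\|^2$, so that
\[
\sum_j\|L_j\varphi\|_V^2\le C\sum_j\|L_j\varphi\|^2 .
\]
The image of $E$ under $\varphi\mapsto(L_1\varphi,\dots,L_m\varphi)$ is thus a subspace of $(L^2)^m$ with relatively compact unit ball, so it is finite dimensional. This map is injective on $E$, because $E\perp\cH$. Therefore $\dim E<\infty$, and for some $\mu>0$
\begin{equation}\label{gap}
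\spec(\Box_b)\subset\{0\}\cup[\mu,\infty).
\end{equation}
In other words, the range of $\Box_b$ is the closed subspace $\cH^\perp$.
\end{proof}

\begin{rem}
The bound in (a) is attained on the standard sphere, where $R=2$ and $\Box_b\bar z_1=2\bar z_1$, as observed in \cite{CCY}.
\end{rem}

\section{Construction of the Embedding}

In this section we deduce embeddability directly from \eqref{key} and \eqref{gap}. Let $S$ be the Szeg\H{o} projector, that is, the orthogonal projection of $L^2$ onto $\cH$.

\begin{prop}\label{reg}
Suppose $P_0\geq0$. If $f$ is smooth, then so is $Sf$, and $\|Sf\|_{2k}\le C_k\|f\|_{2k}$ for every integer $k\ge1$.
\end{prop}

\begin{proof}
Consider the bounded operator
\[
D:V^m\to L^2,\qquad Dv=\sum_jL_j^*v_j .
\]
Its range is orthogonal to $\cH$. Conversely, by \eqref{gap}, each $u\in\cH^\perp$ equals $\Box_b\varphi$ for some $\varphi$ with $\mu\|\varphi\|\le\|u\|$. Taking $v_j=2L_j\varphi$ and using \eqref{key}, we get
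\begin{equation}\label{solve}
u=Dv,\qquad \|v\|_{V^m}\le C\|u\| .
\end{equation}

Let $\Phi_t$, $|t|<1$, be the flow of $T$, and let $U_tf=f\circ\Phi_t$. The flow preserves $\theta$, and with it $\xi$ and the volume form. Hence $U_t$ is unitary on $L^2$ and uniformly bounded on $V$. Put
\[
D_t=U_tDU_{-t},\qquad S_t=U_tSU_{-t}.
\]
Each $U_tL_j^*U_{-t}$ is the sum of a section of $\C\otimes\xi$ and a function, both depending smoothly on $t$. So $D_t:V^m\to L^2$ is a smooth function of $t$ in the operator norm.

Let $D_t^\dagger:L^2\to V^m$ be the Hilbert space adjoint of $D_t$, and put $K_t=D_tD_t^\dagger$. This is a smooth family of bounded self-adjoint operators on $L^2$. The range of $D_t$ is $U_t\cH^\perp$, so the kernel of $K_t$ is $U_t\cH$. If $u\in U_t\cH^\perp$, then by \eqref{solve} we have $u=D_tv$ with $\|v\|_{V^m}\le C\|u\|$, whence
\[
\|u\|^2=\langle D_t^\dagger u,v\rangle_{V^m}\le C\langle K_tu,u\rangle^{1/2}\|u\| .
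\]
Thus $\spec(K_t)\subset\{0\}\cup[c,\infty)$ with $c$ independent of $t$. It follows that
\[
S_t=\frac1{2\pi i}\int_{|\lambda|=c/2}(\lambda-K_t)^{-1}\,d\lambda
\]
is smooth in $t$ in the operator norm.

Now differentiate the identity $U_tSf=S_tU_tf$ at $t=0$, $2k$ times. We find that the distribution $T^{2k}Sf$ lies in $L^2$, with $\|T^{2k}Sf\|\le C_k\|f\|_{2k}$. The principal symbol of $\Box_b$ is nonnegative and vanishes only on multiples of $\theta$. So $\Box_b^k+(-T^2)^k$ is elliptic of order $2k$. Since $\Box_bSf=0$, elliptic regularity gives $Sf\in H^{2k}$ and
\[
\|Sf\|_{2k}\le C_k\big(\|T^{2k}Sf\|+\|Sf\|\big)\le C_k\|f\|_{2k}.\qedhere
\]
\end{proof}

By \eqref{gap}, $\mu\|f-Sf\|^2\le2\|\db f\|^2$. We combine this with Proposition \ref{reg}, the Sobolev inclusion $H^3\subset C^1$, and the interpolation inequality $\|u\|_3\le C\|u\|^{1/4}\|u\|_4^{3/4}$. For smooth $f$ we obtain
\begin{equation}\label{c1}
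\|f-Sf\|_{C^1}\le C\,\|\db f\|^{1/4}\,\|f\|_4^{3/4}.
\end{equation}
It remains to find enough functions which are almost CR. Fix $p\in M$, and let $r$ be the Riemannian distance from $p$, truncated at $1$.

\begin{lem}\label{peak}
For each integer $q\ge2$ there are $z,w\in C^\infty(M)$, vanishing at $p$, such that $(z,w):M\to\C^2$ is an immersion at $p$ and
\[
|\db z|+|\db w|\le Cr^q,\qquad \re w\ge cr^2\qquad\text{on }M.
\]
\end{lem}

\begin{proof}
Take coordinates $(\zeta,x)\in\C\times\R$ centered at $p$, with $Z_{\bar1}=\partial/\partial\bar\zeta$ at $p$. Suppose $Z_{\bar1}g=O(r^l)$ with $l\ge1$. Its Taylor term of degree $l$ equals $\partial Q/\partial\bar\zeta$ for a homogeneous polynomial $Q(\zeta,\bar\zeta,x)$ of degree $l+1$, and then $Z_{\bar1}(g-Q)=O(r^{l+1})$. Starting from $g=\zeta$ and from $g=x$, we obtain
\[
z=\zeta+O(r^2),\qquad s=x+O(r^2),\qquad |Z_{\bar1}z|+|Z_{\bar1}s|=O(r^q).
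\]
Expand
\[
\im s=\kappa|\zeta|^2+\re(\alpha\zeta^2+\beta\zeta x+\gamma x^2)+O(r^3),\qquad\kappa\in\R .
\]
Both $Z_{\bar1}s$ and $Z_1\bar s$ are $O(r^2)$, so at $p$ we have
\[
2i\kappa=Z_{\bar1}Z_1(s-\bar s)=[Z_{\bar1},Z_1]s .
\]
This is nonzero, because $[Z_{\bar1},Z_1]$ is transverse to $\C\otimes\xi$, which is the kernel of $ds$ at $p$. Put
\[
w=s^2-\kappa^{-1}(is+\alpha z^2+\beta zs+\gamma s^2).
\]
Then $Z_{\bar1}w=O(r^q)$ and $\re w=|\zeta|^2+x^2+O(r^3)$. At $p$ we have $dz=d\zeta$ and $dw=-i\kappa^{-1}dx$. Finally, replace $z$ and $w$ by $\chi z$ and $\chi w+1-\chi$, where $0\le\chi\le1$ is a cutoff function with small support which equals $1$ near $p$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}(b): embeddability]
Apply Lemma \ref{peak} with $q=28$. For $\tau\ge1$, let $f=ge^{-\tau w}$, where $g$ is one of $1,z,w$. Then
\[
\|f\|_4\le C\tau^4,\qquad|\db f|\le C\tau r^{28}e^{-c\tau r^2}\le C\tau^{-13}.
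\]
By \eqref{c1}, the smooth CR function $Sf$ satisfies $\|f-Sf\|_{C^1}\le C\tau^{-1/4}$.

Let $\tau\to\infty$. The differentials at $p$ of $S(ze^{-\tau w})$ and $S(we^{-\tau w})$ tend to $dz$ and $dw$, so for large $\tau$ these two functions give an immersion near $p$. The function $S(e^{-\tau w})$ tends to $1$ at $p$ and to $0$ at every other point. Since $p$ was arbitrary, smooth CR functions separate points.

By compactness, finitely many smooth CR functions give an immersion of $M$. An immersion is locally injective, so the pairs of distinct points which it identifies form a compact subset of $M\times M$. Finitely many further CR functions separate all these pairs. Together, the functions chosen embed $M$ in some $\C^n$.
\end{proof}

\end{document}
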